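\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\hal}{\widehat{\alpha}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hTr}{\widehat{\operatorname{Tr}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Prob}{\operatorname{Prob}}
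\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\II}{\mathrm{II}}

\title{When Is a Trivial Quantum Principal Bundle a Crossed Product?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ali Ahmad, Chemissany, Klinger and Leigh identified von Neumann crossed products, which model quantum reference frames, with trivial quantum principal bundles. The identification needs the trivialization to be multiplicative, and triviality alone does not guarantee this. We determine all Lie groups of positive dimension for which a multiplicative trivialization can always be found. There are exactly five: $\R$, $\R\rtimes\Z_2$, $U(1)$, $Pin(2)$ and $SU(2)$. If the base has no finite type I summand, the groups are exactly those with finitely many components and identity component $\R$, $U(1)$, $SU(2)$ or $SO(3)$. The main step is a proof that every cocycle action of $\R$ on a von Neumann algebra with separable predual can be perturbed to a flow. No outerness, Rohlin or injectivity assumption is needed.
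\end{abstract}

\tableofcontents

\section{Introduction}

Imposing a gauge constraint on a quantum system can leave too few observables, and a standard remedy is to adjoin a reference frame first. For a group $G$ acting on a von Neumann algebra $\cB$, the outcome is the crossed product $\cB\rtimes G$ \cite{ACKL1,CLPW}. In \cite{ACKL}, Ali Ahmad, Chemissany, Klinger and Leigh give this construction a geometric meaning. Their main theorem states that crossed products are the same objects as trivial quantum principal bundles \cite{BM} whose structure quantum group is the group von Neumann algebra $\mathcal L(G)$.

The proof passes through Landstad duality \cite{Landstad}, which applies when the trivialization restricts to a homomorphism on $G$. A trivialization, however, is only required to be convolution invertible. In general it produces a \emph{twisted} crossed product, as is well known for Hopf algebras \cite{DT,Majid} and for locally compact quantum groups \cite{VV}. Read literally, the theorem therefore fails for some groups (Example \ref{ex:pauli}). This leaves the question of which groups it is true for. Equivalently, when can a quantum gauge transformation make the frame carry an honest representation of $G$, without enlarging the system? This is the vanishing problem for the 2-cohomology of cocycle actions, and earlier results on it fall into three regimes.
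\begin{enumerate}
\item \textbf{Properly infinite bases.} The twist can be removed for every group, by Sutherland's theorem \cite{Sutherland}.
\item \textbf{Finite bases and discrete groups.} Popa \cite{Popa} showed that free cocycle actions of amenable groups on $\II_1$ factors can be untwisted, and found obstructions for many other groups.
\item \textbf{Finite bases and continuous groups.} Vanishing is known for $\R$ on commutative algebras \cite{CT}. It is known for $\R$ and other abelian groups under the Rohlin property, by Masuda--Tomatsu \cite{MT} and Shimada \cite{Shimada}. Nishihara \cite{Nishihara} proved it for strictly outer cocycle actions of compact groups on the hyperfinite $\II_1$ factor. Houdayer and Marrakchi \cite{HM} recently classified flows of full Connes spectrum on that factor and proved an approximate vanishing theorem in degree one.
\end{enumerate}
The third regime is the one met by an observer whose algebra has type $\II_1$, as in the de Sitter static patch \cite{CLPW}. To our knowledge, the problem there has been open even for a clock, $G=\R$.

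In this work we solve the problem for all Lie groups of positive dimension, with any number of components. Table \ref{tab} summarizes the answer. Here $G^0$ is the identity component, $\Z_2$ acts on $\R$ by reflection, and $Pin(2)$ is the normalizer of $U(1)$ in $SU(2)$.

\begin{table}[h]
\centering
\begin{tabular}{l|l|l}
Bases allowed & Every trivial bundle is a crossed product iff & \\ \hline
properly infinite & always & \cite{Sutherland}\\
no finite type I summand & $G/G^0$ is finite and $G^0\cong\R,\,U(1),\,SU(2)$ or $SO(3)$ & Thm.~\ref{thm:II}\\
all & $G\cong\R,\ \R\rtimes\Z_2,\ U(1),\ Pin(2)$ or $SU(2)$ & Thm.~\ref{thm:all}
\end{tabular}
\caption{The classification for Lie groups of positive dimension.}\label{tab}
\end{table}

In Section \ref{sec:bundles} we translate the question into one about invariant projections. In Section \ref{sec:clock} we prove that every trivial $\R$-bundle is a crossed product, which is the heart of the paper. In Section \ref{sec:class} we treat the remaining good groups, construct obstructions for all the others, and deduce the classification. Appendix \ref{app} collects the standard facts about flows that we use.

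\section{Trivial Bundles and Their Frames}\label{sec:bundles}

In this section we fix definitions and record some standard reductions. Groups are locally compact and second countable, and von Neumann algebras have separable predual.

\subsection{Trivializations Need Not Be Multiplicative}

Let $R:\cP\to\cP\ot\mathcal L(G)$ be a coaction, and let $\ell(g)$ be the canonical unitaries of $\mathcal L(G)$. Put
\[
\cP_g=\{x\in\cP: R(x)=x\otimes\ell(g)\},\qquad \cB=\cP_1 .
\]
Each $\ell(g)$ is grouplike, so an equivariant convolution invertible map sends it to an invertible element of $\cP_g$. As in \cite{ACKL}, we work with these values.

\begin{definition}
$\cP$ is a \emph{trivial $G$-bundle} with base $\cB$ if every $\cP_g$ contains an invertible element. The bundle \emph{is a crossed product} if there are an action of $G$ on $\cB$ and an isomorphism $\cP\cong\cB\rtimes G$ that is the identity on $\cB$ and carries $R$ to the dual coaction.
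\end{definition}

By polar decomposition each $\cP_g$ then contains a unitary. The Polish group
\[
\mathcal E=\{(u,g):u\in\cP_g\text{ unitary}\}
\]
is an extension of $G$ by $U(\cB)$, and it has a Borel section $g\mapsto T_g$. Landstad's theorem \cite{Landstad} says that $\cP$ is a crossed product exactly when $T$ can be chosen to be a continuous homomorphism. Borel homomorphisms of Polish groups are automatically continuous.

Conversely, let $T_g$ be a Borel family of unitaries, in any ambient algebra, that normalize $\cB$ and multiply modulo $U(\cB)$. They define a cocycle action. Its twisted crossed product, with the dual coaction, is a trivial bundle with base $\cB$ \cite{Sutherland,VV}. This bundle is a crossed product exactly when $g\mapsto b_gT_g$ is a homomorphism for some Borel map $b:G\to U(\cB)$. For $\cB=L^\infty(X)$, the obstruction is a class in Moore's group $H^2(G,U(L^\infty(X)))$ \cite{Moore}.

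\begin{example}\label{ex:pauli}
Grade $M_2(\C)$ by $\Z_2\times\Z_2$ using the identity and the three Pauli matrices. This is a trivial quantum principal bundle in the sense of \cite{ACKL}, with base $\C$. The only crossed product of $\C$ by this group is $\C^4$.
\end{example}

\subsection{Partial Cocycles}\label{sec:partial}

Let $\theta$ be a continuous action of $G$ on $M$, extended to $M\ot B(\ell^2)$ by the identity on the second factor. The following notion is Popa's generalized 1-cocycle \cite{PopaB}.

\begin{definition}
A \emph{partial cocycle} with support $p$ is a strongly continuous map $w:G\to M\ot B(\ell^2)$ such that
\[
w_gw_g^*=p,\qquad w_g^*w_g=\theta_g(p),\qquad w_{gh}=w_g\theta_g(w_h).
\]
If a trace is given, the \emph{size} of $w$ is the trace of $p$.
\end{definition}

The formula $\theta^w_g=w_g\theta_g(\cdot)w_g^*$ defines an action on the corner by $p$, which we call a \emph{reduction} of $\theta$. An invariant projection is a constant partial cocycle. Partial cocycles can be transported to equivalent projections and added in countable direct sums. Hence, if arbitrarily small positive sizes occur, then every positive size occurs.

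Given a trivial bundle, we use the usual stabilization \cite{Sutherland}. Let $\mathbf T\in\cP\ot L^\infty(G)$ be the function $x\mapsto T_x$, and set
\[
\Lambda_g=\mathbf T(1\otimes\ell(g))\mathbf T^*,\qquad M=\cB\ot B(L^2(G)),\qquad \theta_g=\Ad\Lambda_g|_M .
\]
Since $T_xT_{g^{-1}x}^*\in\cP_g$, the representation $\Lambda$ satisfies $\Lambda_g\in U(M)(T_g\otimes1)$. Let $e=1\otimes e_{11}$ with $e_{11}$ of rank one. Then $\theta_g(e)\sim e$ for all $g$. Through $w_g\mapsto w_g\Lambda_g$ we obtain the criterion
\begin{equation}\label{eq:crit}
\cP\text{ is a crossed product}\iff e\text{ supports a partial cocycle for }\theta .
\end{equation}
We will use three consequences.

\emph{Types.} The type decomposition of $\cB$ is invariant, so the summands can be treated separately. If $\cB$ is properly infinite then $e\sim1$, and we recover Sutherland's theorem. If $\cB$ is finite, we measure sizes by the center-valued trace, normalized so that $e$ has size $1$. The task is then to find a partial cocycle of size $1$.

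\emph{Corners.} If $e'\le e$ has constant size $1/n$, then $\theta_g(e')\sim e'$, so the corner of $\cP$ by $e'$ is again a trivial bundle. If that bundle is a crossed product, so is $\cP$, by adding $n$ copies. This reduces finite type I bases to commutative ones.

\emph{Disintegration.} Suppose $\theta$ fixes a central subalgebra pointwise, and disintegrate $M$, $\theta$ and $e$ over it. Then $e$ supports a partial cocycle if and only if almost every $e_x$ does. One direction is Fubini's theorem. The other is von Neumann's measurable selection theorem, applied to the Borel set of pairs $(x,w)$ with $w$ a partial cocycle supported by $e_x$.

\begin{remark}
Our results are unchanged if trivializations are required to be strongly continuous. Indeed, $\cP\ot L^\infty(G)$ has the continuous trivialization $g\mapsto(x\mapsto T_{gx}T_x^*)$, and by disintegration it is a crossed product only if $\cP$ is.
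\end{remark}

\section{Clocks Are Never Twisted}\label{sec:clock}

We now take $G=\R$. The essential case is a base that is a $\II_1$ factor, and by \eqref{eq:crit} it is settled by the following result.

\begin{theorem}[Invariant finite projections]\label{thm:flow}
A trace-preserving flow on a factor of type $\II_\infty$ has partial cocycles of every positive size.
\end{theorem}

The proof studies the dual flow and asks whether it transports anything across a given spectral level of a smooth element. If it does, the transported channel is a small partial cocycle for the original flow. If it never does, almost invariant projections can be made exactly invariant. In that case we build an exact eigenunitary for the dual flow, and this also produces a small partial cocycle.

A \emph{system} is a von Neumann algebra $\cA$ with a faithful normal semifinite trace $\Tr$ and a trace-preserving flow $\alpha$. We write $\hA=\cA\rtimes_\alpha\R$, $\alpha_t=\Ad e^{itD}$ and $\delta=i[D,\cdot\,]$. The dual flow $\hal$ and dual trace $\hTr$ are normalized as in Appendix \ref{app}. The letter $K$ denotes absolute constants. Put
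\[
\beta(x)=\sup_{|t|\le1}\|\alpha_t(x)-x\|_1,\qquad \dist(w,w')=\sup_{|t|\le1}\|w_t-w'_t\|_1 ,
\]
and let $\beta^w$ be the same quantity as $\beta$ for the flow $\alpha^w$. Then $\|\alpha_t(x)-x\|_1\le(1+|t|)\beta(x)$. For a unitary cocycle $w$ we have $|\beta^w(x)-\beta(x)|\le2\|x\|\dist(w,1)$. A $\dist$-Cauchy sequence of partial cocycles with a common support converges to a partial cocycle.

\subsection{Transport Across a Spectral Level}

Let $h\in\cA\cap L^1$ satisfy $0\le h\le1$, and suppose that $t\mapsto\alpha_t(h)$ is $C^1$ both in norm and in $L^1$. Define the \emph{velocity} of $h$ by
\begin{equation}\label{eq:v}
v=\lim_{T\to\infty}\frac1T\int_0^Te^{ikh}\,\delta(h)\,e^{-ikh}\,dk .
\end{equation}
The limit exists in $L^1$. To see this, cut by finite projections that commute with $h$ and increase to $1$, and apply the mean ergodic theorem. The element $v$ is bounded, self-adjoint and commutes with $h$. It satisfies $\|v\|_1\le\|\delta h\|_1$, and $\Tr(qv)=\Tr(q\,\delta h)$ whenever $q$ commutes with $h$.

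For a level $c\in(\frac13,\frac23)$, put $s_\eta=1_{[c-\eta,c+\eta]}(h)$. The density of states and the flux at $c$ are
\[
n(c)=\limsup_{\eta\to0}\frac{\Tr(s_\eta)}{\eta},\qquad b(c)=\liminf_{\eta\to0}\frac{\Tr(|v|s_\eta)}{\eta}.
\]
Our first lemma says that the flux is the only obstacle to making $1_{h>c}$ nearly invariant.

\begin{lemma}\label{lem:cut}
Suppose $n(c)<\infty$. For every $\epsilon>0$ there is a unitary cocycle $w$ with
\[
\beta^w(1_{h>c})\le b(c)+\epsilon,\qquad \dist(w,1)\le K\big(\|\delta h\|_1+\Tr(h-h^2)\big).
\]
\end{lemma}

\begin{proof}
Choose $\eta$ so that $[c-\eta,c+\eta]\subset(\frac13,\frac23)$, $\Tr(s_\eta)<\epsilon/4$ and $\Tr(|v|s_\eta)/\eta<b(c)+\epsilon/4$. Let $F$ be a smooth function that rises from $0$ to $1$ across this interval, with $0\le F'\le1/\eta$. Set
\[
H=-\int_0^T(1-k/T)\,e^{ikh}\delta(h)e^{-ikh}\,dk,\qquad \delta_H=\delta+i[H,\cdot\,].
\]
Integration by parts shows that $\delta_Hh$ is the average appearing in \eqref{eq:v}. In particular $\|[H,h]\|_1\le2\|\delta h\|_1$. Duhamel's formula gives
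\[
\|\delta_H(e^{ikh})-ike^{ikh}v\|_1\le|k|\,\|\delta_Hh-v\|_1 .
\]
By Fourier inversion, $\delta_HF(h)\to F'(h)v$ in $L^1$ as $T\to\infty$. Fix $T$ with $\|\delta_HF(h)\|_1\le b(c)+\epsilon/2$.

Let $a=1_{h>3/4}$, $a'=1_{h<1/4}$ and $H_0=H-aHa-a'Ha'$. Then $[H_0,F(h)]=[H,F(h)]$. For the cocycle $w_t=e^{it(D+H_0)}e^{-itD}$ we get
\[
\beta^w(1_{h>c})\le\|\delta_HF(h)\|_1+2\Tr(s_\eta)\le b(c)+\epsilon .
\]

It remains to bound $w$. The block $Y=1_{h>7/8}H_0=1_{h>7/8}H(1-a)$ joins two parts of the spectrum of $h$ that are $\frac18$ apart. Hence
\[
Y=\int_0^\infty e^{-t(h-3/4)}\,1_{h>7/8}[h,H](1-a)\,e^{-t(3/4-h)}\,dt,
\]
and $\|Y\|_1\le16\|\delta h\|_1$. The same bound holds for $1_{h<1/8}H_0$. Fix a smooth function $0\le g\le1$, supported in $(0,1)$ and equal to $1$ on $[\frac18,\frac78]$, and write $g$ for $g(h)$. Then
\[
\|(1-g)H_0\|_1+\|\delta g\|_1\le K\|\delta h\|_1,\qquad\|g\|_1\le K\Tr(h-h^2).
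\]
The derivative of $e^{-itD}(1-g)e^{it(D+H_0)}$ is $e^{-itD}\big(\delta g+i(1-g)H_0\big)e^{it(D+H_0)}$. Therefore
\[
\|w_t-1\|_1\le2\|g\|_1+|t|\big(\|\delta g\|_1+\|(1-g)H_0\|_1\big).\qedhere
\]
\end{proof}

The second lemma turns a nonzero flux into an exact structure. It is modeled on the relations between currents, generalized eigenfunctions and the density of states for one-dimensional ergodic Schr\"odinger operators \cite{DS}. The role of position is played by $D$.

\begin{lemma}\label{lem:channel}
Suppose that $h$ has Arveson spectrum in $[-1,1]$, that $n(c)<\infty$ and that $b(c)>0$. Then the dual flow $\hal$ has a partial cocycle with size in $(0,Kn(c)]$.
\end{lemma}

\begin{proof}
Write $1_I=1_I(D)$, and call $y\in\hA$ \emph{local} if $y=1_Iy1_I$ for some bounded interval $I$. By (A2), the product of $h$ with a local element is local.

\emph{Step 1: approximate eigenfunctions.} Put $j=h-c$ and $\chi=1_{[0,\infty)}$, and define the current
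\[
J=i[h,\chi(D)].
\]
It is local and self-adjoint, and it lies in $L^1(\hA)$ because each $1_Ih1_I$ does. Since $\int_{-L}^L\chi(x+s)\,ds=x+L$ for $|x|\le L$, we have $\int\hal_s(J)\,ds=-\delta h$.

Choose a sign and a sequence $\eta_k\to0$ such that the projections $q_k=s_{\eta_k}1_{\pm v>0}$ satisfy $|\Tr(q_kv)|\ge b(c)\eta_k/3$. They commute with $h$, the ratios $\Tr(q_k)/\eta_k$ are bounded, and
\begin{equation}\label{eq:qk}
\|jq_k\|\le\eta_k,\qquad\|q_kJq_k\|\le2\eta_k,\qquad|\hTr(q_kJq_k)|\ge b(c)\eta_k/3 .
\end{equation}

\emph{Step 2: a normal limit.} Let $\Omega=(1+D^2)^{-1/2}$ and $X_k=\eta_k^{-1/2}\Omega q_k$. By (A1) this sequence is bounded in $L^2(\hA)$, so it defines a vector $X$ in a Hilbert space ultrapower. We have $\hal_s(X)=m_sX$, where $m_s=\hal_s(\Omega)\Omega^{-1}$ is positive, bounded, invertible and norm continuous in $s$.

Let $X^0$ be the orthogonal projection of $X$ onto the closed span of those sequences that are also bounded in operator norm. This projection commutes with $\hal_s$ and with left multiplication by $\hA$. Thus $\hal_s(X^0)=m_sX^0$.

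For $S>0$ consider the truncation $X^S=(X_k1_{|X_k|\le S})_k$. The truncations have orthogonal increments, so they converge as $S\to\infty$. The remainders $X_k1_{|X_k|>S}$ have $L^1$ norm $O(1/S)$, so the limit is $X^0$.

Let $\varphi(y)=\langle yX^0,X^0\rangle$, and let $\rho\in L^1(\hA)_+$ be the density of the normal part of $\varphi$. The functional $\varphi$ is a norm limit of functionals dominated by multiples of $\hTr$. Its singular part therefore vanishes on finite projections, and so on $\hA\cap L^1$. The covariance of $X^0$ gives
\begin{equation}\label{eq:cov}
\hal_s(\rho)=m_s\rho\,m_s .
\end{equation}

Write formally $\Phi=\Omega^{-1}\rho^{1/2}$. For local $y$, the expressions $y\Phi\in L^2$ and $\Phi^*y\Phi\in L^1$ are well defined. We claim that
\begin{equation}\label{eq:sol}
yj\Phi=0\ \text{ for all local }y,\qquad\hTr(\Phi^*J\Phi)\ne0 .
\end{equation}
The first statement follows from
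\[
\|yj\Phi\|_2^2\le\lim_k\eta_k^{-1}\|yjq_k\|_2^2\le\lim_k\eta_k\|yq_k\|_2^2=0 .
\]
For the second, put $J'=\Omega^{-1}J\Omega^{-1}\in\hA\cap L^1$. Then $X_k^*J'X_k=q_kJq_k/\eta_k$ has operator norm at most $2$ by \eqref{eq:qk}. The projection $1_{|X_k|>S}$ has trace $O(S^{-2})$. So truncation at $S$ changes $\hTr(X_k^*J'X_k)$ by $O(S^{-2})$, uniformly in $k$. It follows that
\[
\hTr(\rho J')=\varphi(J')=\lim_k\hTr(q_kJq_k)/\eta_k\neq0 .
\]

\emph{Step 3: the partial cocycle.} By \eqref{eq:cov} there is a polar decomposition
\[
m_s\rho^{1/2}=\hal_s(\rho^{1/2})\,w_s^* ,
\]
where $w_sw_s^*$ is the support of $\rho$. The identity $m_{s+t}=\hal_s(m_t)m_s$ gives $w_{s+t}=w_s\hal_s(w_t)$. Continuity of $w$ follows from the $L^2$-continuity of $m_s\rho^{1/2}$ and $\hal_s(\rho^{1/2})$. So $w$ is a partial cocycle, possibly of infinite size. The reduced flow $\gamma=\hal^w$ satisfies
\[
\gamma_s(\Phi^*y\Phi)=\Phi^*\hal_s(y)\Phi\qquad\text{for local }y .
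\]
Now $\hal_s(J)-J=i[j,y]$ with $y=\chi(D+s)-\chi(D)$ local. By \eqref{eq:sol}, $\Phi^*J\Phi$ is a nonzero, self-adjoint, $\gamma$-invariant element of $L^1$. It has a nonzero spectral projection $r$ of finite trace, lying under its support. Then $rw_s$ is a partial cocycle with support $r$.

\emph{Step 4: its size.} For integers $N\geq2$ let $Y_N=r\Phi^*1_{[-N,N)}\Phi r$. This is the sum of $2N$ consecutive $\gamma_1$-translates of $r\Phi^*1_{[0,1)}\Phi r$. By the mean ergodic theorem in the finite algebra $r\hA r$, $Y_N/2N$ converges in $L^1$ to an element $Y\geq0$.

The kernel projection $r_0\le r$ of $Y$ is $\gamma_1$-invariant, so $\hTr(r_0Y_N)=2N\,\hTr(r_0Y)=0$ for all $N$. Hence $\rho^{1/2}r_0=0$, and $r_0=0$. Since $(4Y_N-Y_{3N})/2N\to Y$, the projections $r_N=1_{(0,\infty)}(4Y_N-Y_{3N})$ satisfy $\hTr(r_N)\to\hTr(r)$.

Fix a smooth real function $\phi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$, and set $W=\phi(D/N)\Phi r_N$. By \eqref{eq:sol}, $jW=[h,\phi(D/N)]\Phi r_N$. By (A2) this commutator is local in $[-3N,3N)$ and has norm at most $K_0/N$, with $K_0$ absolute. Therefore
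\[
W^*j^2W\le\frac{K_0^2}{N^2}\,r_NY_{3N}r_N\le\frac{4K_0^2}{N^2}\,r_NY_Nr_N\le\frac{4K_0^2}{N^2}\,W^*W ,
\]
and $W$ has right support $r_N$. The range projection $f$ of $W$ thus satisfies
\[
\hTr(f)=\hTr(r_N),\qquad f\le1_{[-2N,2N]},\qquad fj^2f\le4K_0^2N^{-2}f .
\]
For $\eta=4K_0/N$ this gives $f(1-s_\eta)f\le f/4$. By (A1),
\[
\tfrac34\hTr(r_N)\le\hTr(s_\eta fs_\eta)\le4N\Tr(s_\eta).
\]
Letting $N\to\infty$ yields $\hTr(r)\le Kn(c)$.
\end{proof}

We will prove Theorem \ref{thm:flow} by contradiction, so we name the situation to be excluded.

\begin{definition}
A system is \emph{$\epsilon_0$-obstructed} if $\hA$ is a factor and $\hal$ has no partial cocycle with size in $(0,\epsilon_0)$.
\end{definition}

By (A3), every nonzero reduction of an $\epsilon_0$-obstructed system is again $\epsilon_0$-obstructed.

\begin{proposition}[Stability]\label{prop:stab}
There is $\epsilon_1>0$, depending only on $\epsilon_0$, with the following property. In an $\epsilon_0$-obstructed system, let $p$ be a projection of finite trace with $\beta(p)<\epsilon_1$. Then there are a unitary cocycle $w$ and an $\alpha^w$-invariant projection $p'$ such that
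\[
\dist(w,1)+\|p-p'\|_1\le K\beta(p).
\]
\end{proposition}

\begin{proof}
We may assume $\beta(p)>0$. Fix a Schwartz probability density $\psi$ whose Fourier transform is supported in $[-1,1]$, and put $h=\int\psi(t)\alpha_t(p)\,dt$. Since $\delta h=-\int\psi'(t)(\alpha_t(p)-p)\,dt$, we have
\[
\|h-p\|_1+\|\delta h\|_1+\Tr(h-h^2)\le K\beta(p).
\]
In particular $\Tr1_{[1/3,2/3]}(h)\le K\beta(p)$. By Lebesgue differentiation, some level $c\in(\frac13,\frac23)$ has $n(c)\le K\beta(p)$. If $\epsilon_1$ is small enough, Lemma \ref{lem:channel} forces $b(c)=0$. Lemma \ref{lem:cut} then gives a cocycle $w^1$ such that $p_1=1_{h>c}$ satisfies
\[
\beta^{w^1}(p_1)\le\tfrac12\beta(p),\qquad\dist(w^1,1)+\|p_1-p\|_1\le K\beta(p).
\]
Repeat the argument with $(\alpha^{w^1},p_1)$, and so on. The projections and the products of the cocycles converge geometrically, and the limits have the stated properties.
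\end{proof}

\subsection{Building an Exact Clock}

We next work in an obstructed system whose trace is finite.

\begin{lemma}\label{lem:slow}
Let $(Q,\alpha)$ be a nonzero $\epsilon_0$-obstructed system with $\Tr(1)<\infty$.
\begin{enumerate}
\item[(a)] For all nonzero invariant projections $f_1,f_2$ and all $\epsilon>0$, there is a nonzero partial isometry $z\in f_2Qf_1$ with $\beta(z)\le\epsilon\Tr(z^*z)$.
\item[(b)] The flow $\alpha$ has partial cocycles of every positive size.
\end{enumerate}
\end{lemma}

\begin{proof}
For each open interval $I$, the space $f_2Qf_1$ contains a nonzero element with spectrum in $\overline I$. Otherwise, choose open intervals with $\overline{I_2-I_1}\subset I$. By (A2), the nonzero projections $g_i=f_i1_{I_i}(D)$ would satisfy $g_2Qg_1=0$. They commute with $e^{itD}$, so $g_2(Q\rtimes\R)g_1=0$, which is impossible in a factor.

Now let $x\ne0$ have spectrum in $[-\kappa,\kappa]$, so that $\|\alpha_t(x)-x\|_2\le\kappa|t|\,\|x\|_2$. Integrate the inequality (A4) over $t\in[-2,2]$. This shows that one of the partial isometries $z=z_a(x)$ is nonzero and satisfies
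\[
\int_{-2}^2\|\alpha_t(z)-z\|_2^2\,dt\le K\kappa\|z\|_2^2 .
\]
Average the inequality $\|\alpha_t(z)-z\|_2\le\|\alpha_{t+s}(z)-z\|_2+\|\alpha_s(z)-z\|_2$ over $s\in[0,1]$. We get $\|\alpha_t(z)-z\|_2\le K\sqrt\kappa\,\|z\|_2$ for $|t|\le1$. The support of $\alpha_t(z)-z$ has trace at most $2\Tr(z^*z)$, so $\beta(z)\le K\sqrt\kappa\,\Tr(z^*z)$. This proves (a).

For (b), take $y\neq0$ with spectrum in $[\kappa/2,\kappa]$. Then $y+y^*$ is not a scalar. Let $x$ be $y+y^*$ minus a median of its distribution. The construction above gives $z=p_+-p_-$ with $\Tr(p_\pm)\le\frac12\Tr(1)$. Since $p_\pm=(z^2\pm z)/2$, the one of larger trace, say $p$, has $\beta(p)\le K\sqrt\kappa\,\Tr(p)$. For small $\kappa$, Proposition \ref{prop:stab} gives a reduction with size in $(0,\frac34\Tr(1)]$. Iterating gives arbitrarily small sizes, and hence all sizes.
\end{proof}

The next lemma follows the exhaustion scheme of Connes and St\o rmer \cite{CS}. It is an analogue, for obstructed systems, of the approximate cocycle vanishing theorem that Houdayer and Marrakchi prove for flows of full Connes spectrum on $\II_1$ factors \cite{HM}.

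\begin{lemma}\label{lem:trans}
In an $\epsilon_0$-obstructed system, let $w^1,w^2$ be partial cocycles of the same finite size $m$, with supports $e_1,e_2$. For every $\epsilon>0$ there is a partial isometry $u$ from $e_1$ onto $e_2$ such that the transported cocycle $uw^1_t\alpha_t(u^*)$ is within distance $\epsilon$ of $w^2$.
\end{lemma}

\begin{proof}
Pass to the reduction $Q$ defined by $w^1\oplus w^2$. Now $e_1,e_2$ are invariant projections with sum $1$, and we need $u$ with $\beta(u)$ small. Invariant central elements of $Q$ are central in $Q\rtimes\R$, hence scalar. So $e_1$ and $e_2$ have the same center-valued trace and are equivalent. Fix a small $\sigma>0$ with $2\sigma m<\epsilon_1$.

Suppose that $f_i\le e_i$ are nonzero projections, invariant for the current flow. Lemma \ref{lem:slow} gives $z\in f_2Qf_1$ with $\beta(z)\le\sigma\Tr(z^*z)$. Apply Proposition \ref{prop:stab} to $z^*z$ in $f_1Qf_1$ and to $zz^*$ in $f_2Qf_2$. We obtain a cocycle $w'$ that commutes with $f_1,f_2$ and is the identity on $1-f_1-f_2$, together with nonzero projections $p_i\le f_i$ that are invariant for the perturbed flow. With $y'=p_2zp_1$, each of the quantities
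\[
\dist(w',1),\qquad\beta^{w'}(y'),\qquad\|p_1-y'^*y'\|_1,\qquad|\Tr(p_1)-\Tr(p_2)|
\]
is at most $K\sigma\Tr(p_1)$.

Start with $f_i=e_i$, replace $f_i$ by $f_i-p_i$, and repeat transfinitely. At limit stages take limits; the cocycles converge because the distances are summable. Later perturbations do not change the flow on earlier pieces. Each step uses up positive trace, so at a countable stage $f_1$ or $f_2$ vanishes. The other then has trace at most $K\sigma m$.

The sum $y$ of the pieces $y'$ is a contraction in $e_2Qe_1$. It satisfies $\|e_1-y^*y\|_1\le K\sigma m$, and $\beta(y)\le K\sigma m$ for the original flow. Since $Q$ is finite and $e_1\sim e_2$, we can write $y=u|y|$ with $u$ a partial isometry from $e_1$ onto $e_2$. Then $\|u-y\|_1\le\|e_1-y^*y\|_1$, so $\beta(u)\le K\sigma m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Let $\theta$ be the flow and $M$ the factor. Suppose the sizes of nonzero partial cocycles are bounded below. Put $\cA=M\rtimes_\theta\R$ and $\alpha=\widehat\theta$. By Takesaki duality (A3), this system is $\epsilon_0$-obstructed for some $\epsilon_0>0$.

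\emph{Step 1: a finite reduction.} Write $\theta_t=\Ad e^{itD_0}$. Let $p_0\in M$ be a projection of small trace $\sigma>0$; this is where we use that $M$ has type $\II$. Fix a smooth, compactly supported, unimodal function $0\le\phi\le1$ with $\int\phi^2>\frac23\int\phi$. Put
\[
h=p_0\,\phi(D_0/L)\,p_0\in\cA .
\]
By (A1), $\|\delta h\|_1\le2\sigma$ and $\Tr(h)=\sigma L\int\phi$. The Plancherel formula and the continuity of $t\mapsto\|p_0\theta_t(p_0)\|_2$ give $\Tr(h^2)/L\to\sigma\int\phi^2$ as $L\to\infty$. Hence
\[
\Tr(1_{h>2/3})\ge\Tr(h^2-\tfrac23h)\to\infty .
\]
Fix $L$ so that this trace exceeds $1$. Since $\|v\|_1\le2\sigma$, some level $c\in(\frac13,\frac23)$ has $n(c)<\infty$ and $b(c)\le K\sigma$. By Lemma \ref{lem:cut}, after a perturbation the projection $1_{h>c}$ has $\beta\le K\sigma$. For small $\sigma$, Proposition \ref{prop:stab} gives a partial cocycle $W^0$ for $\alpha$, with support $e_0$ and size $m\in(0,\infty)$. By Lemma \ref{lem:slow}(b), $\alpha$ has partial cocycles of every size.

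\emph{Step 2: an eigenunitary.} Fix $\lambda>0$ with $\lambda m<\epsilon_0$, and set $w^0=W^0$. For $n\geq1$ choose a partial cocycle $w^n$ of size $2^{-n}m$. We construct partial cocycles $W^n$ with support $e_0$, each identified with
\[
\bigoplus_{k=0}^{2^n-1}e^{ik\lambda t}\,w^n_t .
\]
Given $W^n$, use Lemma \ref{lem:trans} to transport $w^{n+1}_t\oplus e^{i2^n\lambda t}w^{n+1}_t$ to within $4^{-n}$ of $w^n$. Substitute it for $w^n$ in each summand. This defines $W^{n+1}$, and $\dist(W^{n+1},W^n)\le2^{-n}$. Let $W$ be the limit.

Let $u_n$ be the partial isometry that shifts the $k$-th summand of $W^n$ onto the next one, for $k<2^n-1$. Then $\alpha^{W^n}_t(u_n)=e^{i\lambda t}u_n$. Moreover $u_{n+1}$ extends $u_n$, and $\Tr(e_0-u_n^*u_n)=2^{-n}m$. So $u_n$ converges to a unitary $u$ of the corner by $e_0$, and
\[
\alpha^W_t(u)=e^{i\lambda t}u .
\]

\emph{Step 3: the contradiction.} Work in the crossed product of the reduction $\alpha^W$, with generator $D$. We have $u^*Du=D+\lambda$. Put $r=1_{[0,\lambda)}(D)$. Then $u$ is fixed by $\hal$, and the projections $u^kru^{-k}$, $k\in\Z$, form a partition of unity. It follows that
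\[
w_s=\sum_{k\in\Z}r\,u^k\,\hal_s(r)
\]
is a strongly continuous family of partial isometries from $\hal_s(r)$ onto $r$. It satisfies
\[
w_s\hal_s(w_t)=\sum_{l}r\Big(\sum_ku^k\hal_s(r)u^{-k}\Big)u^l\,\hal_{s+t}(r)=w_{s+t}.
\]
This is a partial cocycle for the dual flow of size $\lambda m<\epsilon_0$, a contradiction.
\end{proof}

\subsection{From Factors to Arbitrary Bases}

It remains to allow a center. We treat the reflection at the same time, since it will be needed later.

\begin{theorem}[Vanishing for flows]\label{thm:R}
Every trivial $\R$-bundle is a crossed product. Equivalently, every Borel cocycle action of $\R$ on a von Neumann algebra with separable predual can be perturbed to a flow. Every trivial $(\R\rtimes\Z_2)$-bundle with commutative base is also a crossed product.
\end{theorem}

\begin{proof}
Let $G$ be either group. We may assume that $\cB$ is finite. Write its center as $L^\infty(X)$ for a standard Borel $G$-space $X$. We treat the set of $\R$-fixed points and its complement separately.

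Suppose first that $\R$ has no fixed points. By the Ambrose--Kakutani theorem in Borel form \cite{Wagh}, there is a Borel set $Y\subset X$ that each trajectory visits at a locally finite set of times, unbounded in both directions. If $G$ contains the reflection, replace $Y$ by its union with its mirror image. The first return map and the reflection then define an action on $Y$ of $\Gamma=\Z$ or $\Gamma=\Z\rtimes\Z_2=\Z_2*\Z_2$. The groupoid $\Gamma\ltimes Y$ is the restriction of $G\ltimes X$ to $Y$.

Disintegrate $\theta$ into an action of $G\ltimes X$ on the field of factors $M_x$. Use the flow to identify $M_x$ with the fiber at the last visit of $x$ to $Y$. Then $\theta$ is the pullback of an action $\theta^0$ of $\Gamma$ on $\int_Y^\oplus M_y$. Since $\theta_g(e)\sim e$ for all $g$, Fubini's theorem shows that $e$ is equivalent to the pullback of a projection $e^0$ with $\theta^0_\gamma(e^0)\sim e^0$ for all $\gamma\in\Gamma$.

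Every trivial $\Gamma$-bundle is a crossed product, because $\Gamma$ is a free product of cyclic groups. Indeed, a generator of infinite order can be lifted arbitrarily. A lift $T$ of an involution becomes an involution after division by a Borel square root of $T^2$. So $e^0$ supports a partial cocycle, and its pullback verifies \eqref{eq:crit}.

Suppose now that $\R$ fixes $X$ pointwise. For $G=\R$, disintegration reduces us to a factor $M$. The flow preserves its trace, because $\theta_t(e)\sim e$. If $M$ has type I, the flow is implemented by a unitary group in $M$ and can be perturbed to the trivial flow. If $M$ has type $\II$, Theorem \ref{thm:flow} applies.

Finally let $G=\R\rtimes\Z_2$ and let $\cB$ be commutative. Lift $\R$ to a unitary group $U_t$, and lift the reflection to an involution $T$. Then $TU_tT=e^{itf}U_{-t}$ for a real measurable function $f$ on $X$. Conjugating by $T$ again shows that $f$ is invariant under the reflection. Hence $T$ and $e^{-itf/2}U_t$ define a representation of $G$.
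\end{proof}

\section{The Classification}\label{sec:class}

In this section we first complete the list of groups for which the twist can be removed. We then show that three obstructions exclude all other Lie groups.

\subsection{Groups of Rank One}

\begin{proposition}\label{prop:good}
Let $\cP$ be a trivial $G$-bundle with base $\cB$. It is a crossed product in each of the following cases.
\begin{enumerate}
\item[(a)] $\cB$ has type $\II_1$, $G/G^0$ is finite, and $G^0$ is $\R$, $U(1)$, $SU(2)$ or $SO(3)$.
\item[(b)] $\cB$ is commutative and $G$ is a closed subgroup of $SU(2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Suppose first that $G$ is connected. The case $G=\R$ is Theorem \ref{thm:R}, so let $G$ be compact. By disintegration we may assume that $G$ acts ergodically on the center. The center-valued trace is then scalar on the fixed point algebra $M^G$. Averaging over $G$ shows that it is semifinite there, with infinite total mass.

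If $M^G$ had a minimal projection $r$, then $G$ would act ergodically on the type $\II_1$ algebra $rMr$. This is impossible. An ergodic action of $U(1)$ is on a commutative algebra. By Wassermann's theorem \cite{Wassermann}, an ergodic action of $SU(2)$, and hence of $SO(3)$, is on an algebra of type I. So $M^G$ is diffuse and contains a projection of size $1$.

In general let $n=[G:G^0]$, with coset representatives $g_1,\dots,g_n$. Apply the connected case to a corner $e'$ of size $1/n$. We get a representation $V_h=w_h\Lambda_h$ of $G^0$ on $e'$. Define $g\cdot i$ by $gg_i\in g_{g\cdot i}G^0$. The induced representation
\[
g\mapsto\sum_i\Lambda_{g_{g\cdot i}}\,V_{g_{g\cdot i}^{-1}gg_i}\,\Lambda_{g_i}^*\otimes e_{g\cdot i,\,i}
\]
defines a partial cocycle with support $\bigoplus_i\theta_{g_i}(e')$, which has size $1$.

(b) By disintegration we may assume $\cB=L^\infty(G/H)$ with $H$ closed. Shapiro's lemma \cite{Moore} identifies $H^2(G,U(\cB))$ with $H^2(H,\T)$. Up to conjugacy, $H$ is finite, $U(1)$, $Pin(2)$ or $SU(2)$. The Sylow subgroups of a finite subgroup of $SU(2)$ are cyclic or generalized quaternion, so its Schur multiplier vanishes. The vanishing for $U(1)$ and $SU(2)$ is classical.

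In a central extension of $Pin(2)$ by $\T$, lift $U(1)$ to a homomorphism $u$, and let $T$ lift an element of the other component. Then $Tu(z)T^{-1}=z^ku(z)^{-1}$ for some $k\in\Z$, and $T^2\in\T\,u(-1)$. Since $T$ commutes with $T^2$, the integer $k$ is even. Replacing $u(z)$ by $z^{-k/2}u(z)$ and rescaling $T$ splits the extension.
\end{proof}

\subsection{Three Obstructions}

It is enough to find an obstruction on a closed subgroup.

\begin{lemma}\label{lem:ind}
Let $H\subset G$ be closed. If some trivial $H$-bundle with base $\cB_0$ is not a crossed product, then the same is true of some trivial $G$-bundle with base $L^\infty(G/H)\ot\cB_0$.
\end{lemma}

\begin{proof}
Let $\mathcal E_0\to H$ be the given extension, with Borel section $T^0$. Let $c:G\times G/H\to H$ be the cocycle of a Borel section of $G\to G/H$, and let $\lambda$ be the quasi-regular representation of $G$ on $L^2(G/H)$. The unitaries $T_g=\lambda(g)\,T^0_{c(g,\cdot)}$ define a cocycle action on $L^\infty(G/H)\ot\cB_0$.

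An untwisting of it gives a measurable cocycle $G\times G/H\to\mathcal E_0$ that lifts $c$. By Mackey's theorem \cite[Ch.~V]{Varadarajan}, cohomology classes of cocycles on $G/H$ with values in a Polish group correspond bijectively to conjugacy classes of continuous homomorphisms from $H$. The class of $c$ corresponds to the identity of $H$. We obtain a homomorphism $H\to\mathcal E_0$ that covers an inner automorphism of $H$. A conjugate of it splits the extension.
\end{proof}

The first obstruction is the scalar one. For $p$ prime, the groups $\Z_p\times\Z_p$ and $\Z\times\Z_p$ carry nontrivial alternating bicharacters, where $\Z_p=\Z/p\Z$. Each of them therefore has a trivial bundle with base $\C$ that is not a crossed product.

The second obstruction is a quantization of size. Passing to a corner in order to produce a twist is a device of Popa \cite{PopaB}.

\begin{lemma}\label{lem:torus}
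There is a trivial $\T^2$-bundle over the hyperfinite $\II_1$ factor that is not a crossed product.
\end{lemma}

\begin{proof}
Let $N$ be an irrational rotation factor with its ergodic action of $\T^2$. The algebra $N\rtimes\T^2$ is a type I factor. In it, $\int\lambda_g\,dg$ is a minimal projection of dual trace $1$, where $dg$ is normalized Haar measure. For a projection $p\in N$ of trace $\frac12$, the corner $p(N\rtimes\T^2)p$ is a trivial bundle over $pNp$. A multiplicative trivialization $V$ would give a projection $\int V_g\,dg$ of dual trace $\frac12$, which is impossible.
\end{proof}

The third obstruction comes from heavy tails. It applies even to the $ax+b$ group, which has no scalar anomaly.

\begin{lemma}\label{lem:tails}
Let $A$ be a closed, normal, abelian, non-discrete subgroup of $H$, and suppose that $L=H/A$ is not compact. Let $N$ be a finite factor. Then there are a commutative algebra $\cZ$ and a trivial $H$-bundle with base $\cZ\ot N$ that is not a crossed product.
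\end{lemma}

\begin{proof}
The dual group $V=\widehat A$, written additively, is not compact. The group $L$ acts on it by $(g\chi)(a)=\chi(g^{-1}ag)$.

\emph{Step 1: random data.} We construct two independent i.i.d.\ sequences, $(\gamma_n)_{n\in\Z}$ in $L$ and $(\xi_n)_{n\in\Z}$ in $V$. Write $W_n=\gamma_0\cdots\gamma_{n-1}$ and $\zeta_n=\sum_{k=0}^{n-1}W_k\xi_k$. We require:
\begin{enumerate}
\item[(i)] almost surely, $W_n$ and $\gamma_{-1}^{-1}\cdots\gamma_{-n}^{-1}$ tend to infinity in $L$;
\item[(ii)] $\liminf_n\Prob(\zeta_n\in C-W_nC)=0$ for every compact $C\subset V$.
\end{enumerate}

If $L$ is not unimodular, let $\gamma_n$ be a constant element of modulus different from $1$. Otherwise give $\gamma_n$ the law $\sum_j\pi_j/(j(j+1))$, where the probability measure $\pi_j$ has Haar density at most $2^{-j}$. Conditioning on all steps but one, we find for compact $C\subset L$ and every $j$ that
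\[
\Prob(W_n\in C)\le(1-1/j)^n+2^{-j}\,|C| .
\]
With $j=\lceil\sqrt n\rceil$ this is summable in $n$. The same holds for the backward products, so (i) follows from the Borel--Cantelli lemma.

For (ii), let $C_j$ be increasing compact sets whose interiors cover $V$, and put $n_j=4^j$. Choose compact sets $E_j\subset V$ such that, with probability at least $1-1/j$,
\[
W_k^{-1}(C_j-W_{n_j}C_j)\subset E_j\qquad\text{for all }0\le k<n_j .
\]
Since $V$ is not compact, there is a probability measure $\mu_j$ on $V$ that gives each translate of $E_j$ mass at most $1/j$. Give $\xi_n$ the law $\sum_j2^{-j}\mu_j$. With probability tending to $1$, some $\xi_k$ with $0\le k<n_j$ is drawn from $\mu_j$. Conditioning on all the other variables gives $\Prob(\zeta_{n_j}\in C_j-W_{n_j}C_j)\to0$.

\emph{Step 2: the bundle.} Let $(\Xi,\sigma)$ be the shift space of these sequences, and lift $\gamma_0$ to $H$ by a Borel section. The nonsingular map
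\[
S(\omega,x)=(\sigma\omega,\,x\gamma_0(\omega))
\]
acts on $\Xi\times H$ and on $\Xi\times L$, and commutes with left translations. By (i), after discarding a null subset of $\Xi$, it has a Borel fundamental domain in $\Xi\times L$. Put
\[
\mathcal D=L^\infty(\Xi\times H)^S,\qquad\cZ=\mathcal D^A=L^\infty(\Xi\times L)^S .
\]
Using the fundamental domain, choose a Borel function $f:\Xi\times L\to V$ with
\begin{equation}\label{eq:f}
f(S(\omega,x))-f(\omega,x)=x\,\xi_0(\omega).
\end{equation}
Let $H$ act on such functions by $(gf)(\omega,x)=g\,f(\omega,g^{-1}x)$. The right side of \eqref{eq:f} is $H$-invariant. So $c_g=gf-f$ is an $S$-invariant 1-cocycle, and it vanishes for $g\in A$.

Choose a Borel family of unitaries $u_g\in\mathcal D$ with $a(u_g)=c_g(a)\,u_g$ for all $a\in A$. To do so, solve this equation over the fundamental domain with a Borel section of $H\to L$, and extend by $S$-invariance. The element $u_g\,g(u_h)\,u_{gh}^*$ is $A$-invariant, so it lies in $\cZ$. Hence the unitaries $u_g\lambda_g\in\mathcal D\rtimes H$ define a cocycle action on $\cZ$. Extend it trivially to $\cZ\ot N$.

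\emph{Step 3: it does not untwist.} An untwisting gives a continuous 1-cocycle $w_g\in U(\mathcal D\ot N)$ with $a(w_g)=c_g(a)w_g$. Its restriction to $A$ is a unitary representation in $\cZ\ot N$. The cocycle identity for $g\,(g^{-1}ag)=ag$ reads
\[
g(w_{g^{-1}ag})=c_g(a)\,w_g^*w_aw_g .
\]
Apply the trace of $N$. The function $\varphi(a)=(\mathrm{id}\otimes\tau)(w_a)\in\cZ$ satisfies $g(\varphi(g^{-1}ag))=c_g(a)\varphi(a)$.

Now $\varphi$ is the Fourier transform of an $S$-invariant field of probability measures on $V$. Translate this field by $-f$. The last identity says that the translated field is $H$-equivariant, so it has the form $(\omega,x)\mapsto x\nu_\omega$ almost everywhere. By \eqref{eq:f}, $\nu_\omega=\xi_0+\gamma_0\nu_{\sigma\omega}$. Therefore
\[
\nu_\omega=\zeta_n+W_n\nu_{\sigma^n\omega}\qquad\text{for all }n\ge1 .
\]
Choose a compact $C\subset V$ with $\Prob(\nu_\omega(C)>\frac12)>\frac34$. For every $n$, with probability at least $\frac12$, both $C$ and $\zeta_n+W_nC$ have $\nu_\omega$-measure greater than $\frac12$. They then intersect, so $\zeta_n\in C-W_nC$. This contradicts (ii).
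\end{proof}

\subsection{The Complete List}

The third obstruction already restricts the group severely.

\begin{lemma}\label{lem:group}
Let $G$ be a Lie group of positive dimension in which every closed abelian subgroup of positive dimension is cocompact in its normalizer. Then either $G$ is compact, or $G^0\cong\R$ and $G/G^0$ is finite.
\end{lemma}

\begin{proof}
Suppose $G^0$ is semisimple. If it were not compact, its Iwasawa decomposition would contain a closed $ax+b$ subgroup, whose translations violate the hypothesis. So $G^0$ is compact. Let $T$ be a maximal torus. Its normalizer $N_G(T)$ is compact by hypothesis, and $G=G^0N_G(T)$ by conjugacy of maximal tori. Thus $G$ is compact.

Otherwise, the closure of the last nontrivial derived subgroup of the radical is a connected abelian subgroup $A\ne1$ that is normal in $G$. Hence $G/A$ is compact. Suppose $G$ is not compact. The maximal torus of $A$ is normal in $G$, so it is trivial. Thus $A\cong\R^k$, and applying the hypothesis to a line gives $k=1$. The compact connected group $G^0/A$ acts trivially on $A$, so $G^0\cong\R\times C$ with $C$ compact and connected. A circle in $C$ would violate the hypothesis. So $G^0=A$, and $G/G^0$ is finite.
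\end{proof}

We can now state the two classification theorems.

\begin{theorem}[Bases without finite type I summand]\label{thm:II}
For a Lie group $G$ of positive dimension, the following are equivalent:
\begin{enumerate}
\item Every trivial $G$-bundle whose base has no finite type I summand is a crossed product.
\item $G/G^0$ is finite and $G^0$ is isomorphic to $\R$, $U(1)$, $SU(2)$ or $SO(3)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $2\Rightarrow1$ follows from Proposition \ref{prop:good}(a) and the properly infinite case.

Assume 1. By Lemma \ref{lem:ind}, and by Lemma \ref{lem:tails} with $N$ of type $\II_1$, the group satisfies the hypothesis of Lemma \ref{lem:group}. If $G$ is not compact we are done. If it is compact, Lemmas \ref{lem:ind} and \ref{lem:torus} show that it contains no $\T^2$. So $G^0$ has rank one and is $U(1)$, $SU(2)$ or $SO(3)$.
\end{proof}

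\begin{theorem}[Arbitrary bases]\label{thm:all}
For a Lie group $G$ of positive dimension, the following are equivalent:
\begin{enumerate}
\item Every trivial $G$-bundle is a crossed product.
\item Every trivial $G$-bundle with commutative base is a crossed product.
\item $G$ is isomorphic to $\R$, $\R\rtimes\Z_2$, $U(1)$, $Pin(2)$ or $SU(2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $1\Rightarrow2$ is immediate. For $3\Rightarrow1$, Theorem \ref{thm:II} handles every summand of the base except the finite type I part. That part reduces to a commutative base by Section \ref{sec:partial}, and is covered by Theorem \ref{thm:R} and Proposition \ref{prop:good}(b).

Assume 2. By Lemma \ref{lem:ind}, $G$ has no closed subgroup $\Z_p\times\Z_p$ or $\Z\times\Z_p$. By Lemmas \ref{lem:ind} and \ref{lem:tails} with $N=\C$, Lemma \ref{lem:group} applies to $G$.

If $G^0\cong\R$, then $G=\R\rtimes F$ with $F$ finite and acting by signs. An element of prime order $p$ in $F$ that acts trivially would give a closed $\Z\times\Z_p$. So $G$ is $\R$ or $\R\rtimes\Z_2$.

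If $G$ is compact, a maximal torus $T$ is a circle, because $\T^2\supset\Z_2\times\Z_2$. An element outside $T$ that centralizes $T$ would generate with it a group $T\times\Z_n$ with $n>1$, which contains some $\Z_p\times\Z_p$. So $T$ is its own centralizer, and $N_G(T)/T$ has order at most two. Recall that $G=G^0N_G(T)$. If $G^0$ is $SU(2)$ or $SO(3)$, it already contains $N_G(T)$, so $G=G^0$. If $G^0=T$, then $G$ is $U(1)$, $O(2)$ or $Pin(2)$. Both $SO(3)$ and $O(2)$ contain $\Z_2\times\Z_2$, which leaves $U(1)$, $Pin(2)$ and $SU(2)$.
\end{proof}

\section{Discussion}

We have found the exact range, among Lie groups of positive dimension, in which the correspondence of \cite{ACKL} holds without assuming a multiplicative trivialization. Time translations, a single $U(1)$ charge and spin always admit an honest frame, whatever the algebra of the system. For time translations, Theorem \ref{thm:R} removes the Rohlin hypothesis from the vanishing statement of \cite{MT}. Theorem \ref{thm:flow} can be read as a noncommutative cross-section theorem, since for a commutative algebra a transversal to a flow gives a partial cocycle for its dual.

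The list is much shorter than the list of groups without projective anomalies. The groups $SU(3)$, $SL(2,\C)$, the universal cover of the Poincar\'e group and the $ax+b$ group all have $H^2(G,\T)=0$. Each of them nevertheless has a trivial bundle over a type $\II_1$ algebra that is not a crossed product. For such groups, charts in a quantum orbifold of the kind proposed in \cite{ACKL} must be allowed to be twisted, or be given properly infinite bases, or have multiplicativity imposed as a separate axiom.

Several questions remain.
\begin{enumerate}
\item \textbf{Factor bases.} The counterexamples in Lemmas \ref{lem:ind} and \ref{lem:tails} use the center of the base. We have not classified the Lie groups for which the correspondence holds over all $\II_1$ \emph{factors}. That class contains the groups of Theorem \ref{thm:II} and excludes $\T^2$.
\item \textbf{Dimension zero.} We have not treated discrete groups. Free products of cyclic groups satisfy the correspondence for all bases, by the lifting argument in the proof of Theorem \ref{thm:R}. The general case is tied to Popa's vanishing cohomology problem \cite{Popa}.
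\item \textbf{Explicit clocks.} The proof of Theorem \ref{thm:flow} is by contradiction and gives no formula for the gauge transformation. It would be useful to have one, and to know whether a twist close to the identity can always be removed by a gauge transformation close to the identity.
\end{enumerate}

\appendix
\section{Flows and Their Crossed Products}\label{app}

Let $(\cA,\Tr,\alpha)$ be a system. The crossed product $\hA$ is generated by $\cA$ and the unitaries $e^{itD}$, and the dual flow fixes $\cA$ and satisfies $\hal_s(\phi(D))=\phi(D+s)$. Facts (A1)--(A3) are standard; see \cite{Takesaki}.

\begin{itemize}
\item[(A1)] The dual trace $\hTr=\Tr\circ\int_\R\hal_s(\cdot)\,ds$ is $\hal$-invariant. It satisfies $\|a\,\phi(D)\|_2=\|a\|_2\|\phi\|_{L^2(\R)}$ and the Plancherel formula
\[
\Big\|\int a_te^{itD}dt\Big\|_2^2=2\pi\int\|a_t\|_2^2\,dt .
\]

\item[(A2)] If the Arveson spectrum of $x\in\cA$ misses $\overline{I_2-I_1}$, then $1_{I_2}(D)\,x\,1_{I_1}(D)=0$. If the spectrum lies in $[-1,1]$, then $\|\delta x\|\le\|x\|$. For Schwartz $\phi$, Fourier inversion gives $\|[x,\phi(D/N)]\|\le K_\phi\|\delta x\|/N$.

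\item[(A3)] For a partial cocycle $w$ with support $p$, the crossed product of the reduction $\alpha^w$ is the corner of $\hA\ot B(\ell^2)$ by $p$, with the restricted dual flow and dual trace. By Takesaki duality, $\hA\rtimes_{\hal}\R\cong\cA\ot B(L^2(\R))$, and the bidual flow is cocycle conjugate to $\alpha\otimes\mathrm{id}$ up to a reversal of time.

\item[(A4)] For $x=u|x|\in L^2(\cA)$ and $a>0$, put $z_a(x)=u\,1_{|x|^2>a}$. Then
\[
\int_0^\infty\|z_a(x)\|_2^2\,da=\|x\|_2^2,\qquad
\int_0^\infty\|z_a(x)-z_a(y)\|_2^2\,da\le K\|x-y\|_2\big(\|x\|_2+\|y\|_2\big).
\]
For positive $x,y$ this is Connes' inequality \cite[Lemma 1.2.6]{Connes}. The general case follows by applying it to the positive parts of $\left(\begin{smallmatrix}0&x^*\\x&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&y^*\\y&0\end{smallmatrix}\right)$.
\end{itemize}

\end{document}
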